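\documentclass[DIV=15,abstract=true]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sh}{sh}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\F}{\mathbb F}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Xb}{\overline X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\bT}{\mathbb T}

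\title{On the Chow groups of Deligne--Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the rational Picard group of every Deligne--Lusztig variety of full support, in all Dynkin types and all characteristics. A closed formula replaces the recent recursion of Barinaga. It follows from the Tate conjecture for the smooth compactifications, which we prove in every codimension outside type ${}^2F_4$, and for divisors in type ${}^2F_4$. We also compute all rational Chow groups of Coxeter varieties. Hansen's conjecture that they vanish in positive codimension holds exactly in the types $A_n$, ${}^2A_n$, ${}^2D_n$, ${}^2B_2$ and ${}^2G_2$.
\end{abstract}

\tableofcontents

\section{Introduction}

The varieties of Deligne and Lusztig \cite{DL} were introduced for the sake of their cohomology, and much less is known about their algebraic cycles. These were studied by Hansen \cite{Ha99,Ha02} and recently by Barinaga \cite{Ba}. Our aim is to determine them with rational coefficients.

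Let $G$ be a connected reductive group over $\overline{\F}_p$ with irreducible root system, and let $F$ be an endomorphism some power of which is a Frobenius. Let $(W,S)$ be the Weyl group and $F^+$ the free monoid on $S$. A word $w\in F^+$ defines a Deligne--Lusztig variety $X(w)$ with smooth compactification $\Xb(w)$. The word has \emph{full $F$-support} if it meets every $F$-orbit in $S$, and it is \emph{$F$-Coxeter} if it meets each orbit exactly once. We state Hansen's conjecture as in \cite{Ba}.

\begin{conj}[Hansen]\label{conj:Hansen}
If $c$ is $F$-Coxeter, then $\CH^k(X(c))_{\mathbb Q}=0$ for all $k>0$.
\end{conj}

The main theorem of \cite{Ba} expresses $\Pic(X(svF(s)))_{\Ql}$ in terms of shorter words, under a vanishing hypothesis. This recursion settles untwisted type $A$. In other types it stops at the elements of minimal length in their $F$-conjugacy class, for most of which the Picard group was unknown. Our first result covers all types and needs no such hypothesis.

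Let $\mathcal H$ be the Hecke algebra of $W$, with $(T_s-v^2)(T_s+1)=0$. For $w=s_1\cdots s_n\in F^+$ put $T_w=T_{s_1}\cdots T_{s_n}$. For each $F$-stable irreducible representation $E$ of $W$, choose a real extension $\tilde E$ to $W\rtimes\langle F\rangle$. Let $\tilde E_v$ be the corresponding module for $\mathcal H\rtimes\langle F\rangle$, and let $R_{\tilde E}=|W|^{-1}\sum_x\tr(xF,\tilde E)R_x$ be the almost character, where $R_x=\sum_i(-1)^i[H^i_c(X(x))]$.

\begin{theorem}\label{thm:Pic}
Let $w\in F^+$ have full $F$-support and not be $F$-Coxeter. The character of $G^F$ on $\Pic(X(w))_{\Ql}$ is
\[
\sum_E a_{\tilde E}(w)\,R_{\tilde E},
\]
where $a_{\tilde E}(w)$ is the coefficient of $v^{2l(w)-2}$ in $\tr(T_wF,\tilde E_v)$.
\end{theorem}

The $F$-Coxeter case is part of Theorem \ref{thm:Cox} below. Both results come from the following. Write $H^{2k}(X(w))_{\rm pure}$ for the subspace of weight $2k$.

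\begin{theorem}\label{thm:Tate}
Let $w\in F^+$ and $k\ge0$. If $G^F$ has type ${}^2F_4$, assume that $k\le1$ or that $w$ is $F$-Coxeter. Then the cycle maps
\[
\CH^k(\Xb(w))_{\Ql}\to H^{2k}(\Xb(w)),\qquad \CH^k(X(w))_{\Ql}\to H^{2k}(X(w))_{\rm pure}
\]
are isomorphisms.
\end{theorem}

We do not know how to remove the assumption in type ${}^2F_4$. What is missing is a nonzero cycle class for five of the ten cuspidal unipotent representations.

\begin{theorem}\label{thm:Cox}
Let $c$ be $F$-Coxeter and $k>0$. The representation $\CH^k(X(c))_{\Ql}$ is multiplicity free. It vanishes except in the following cases, where $m$ is the number of its irreducible constituents.
\[
\begin{array}{c|l||c|l}
\text{Type}&(k,m)&\text{Type}&(k,m)\\\hline
B_n,\ C_n&(1,1)&E_8&(2,1),\ (3,2),\ (4,6)\\
D_n&(2,1)&{}^3D_4&(1,1)\\
G_2&(1,3)&{}^2E_6&(2,2)\\
F_4&(1,1),\ (2,4)&{}^2F_4&(1,5)\\
E_6,\ E_7&(2,1),\ (3,2)&&
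\end{array}
\]
So Conjecture \ref{conj:Hansen} holds if and only if the type is $A_n$, ${}^2A_n$, ${}^2D_n$, ${}^2B_2$ or ${}^2G_2$.
\end{theorem}

In type $C_n$ this contradicts the vanishing of $\Pic(X(c))_{\mathbb Q}$ that is quoted in \cite[\S4.2]{Ba} from \cite[Corollary 4]{Ha02}. The smallest case can be checked by hand. For $\mathrm{Sp}_4(\F_2)$, one of the Coxeter varieties is the smooth cubic surface $\langle x,Fx\rangle=0$ in $\Pro^3$ with the $15$ rational isotropic lines removed. These lines span a lattice of rank $6$, while the cubic has Picard number $7$.

Several cases of Theorem \ref{thm:Tate} were known. Untwisted type $A$ is treated by Orlik \cite{Or}, see also \cite[\S4.6]{Ba}. The unipotent principal series part for $\Xb(w)$ is \cite[\S4.3]{Ba}, which rests on work of Lusztig \cite{Lu98} and Digne--Michel--Rouquier \cite{DMR}. Li and Zhang \cite[\S6.3]{LZ} proved the Tate conjecture for certain closed Deligne--Lusztig varieties of type ${}^2D_n$. G\"ortz and Schr\"oer \cite{GS} showed that one of the compactified Coxeter surfaces of $\mathrm{Sp}_4(\F_2)$ is a K3 surface of Picard number $22$.

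By \cite{DMR}, it suffices to find one nonzero cycle class for each cuspidal unipotent representation that occurs in even degree. To do so, we consider the part of the cohomology on which a unipotent subgroup acts by a generic character. This space and its algebraic classes do not depend on the rational form of the character, but the unipotent representations that contribute to it do. Changing the form therefore carries cycles from non-cuspidal representations to cuspidal ones.

The generic characters and their twists are those of Kawanaka \cite{Ka}. Proposition \ref{prop:bijection} is a geometric relative of the multiplicity theorem of Brunat--Dudas--Taylor \cite{BDT} for good $p$. We prove it directly because we need all $p$. The argument is guided by the appearance of Lusztig's finite groups in the work of Losev--Ostrik \cite{LO}, and by Lusztig's description of unipotent representations as a categorical centre \cite{Lu15}.

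Section \ref{sec:alg} makes the reduction to cuspidal representations. Section \ref{sec:Wh} sets up the general mechanism, and Section \ref{sec:cusp} applies it type by type. The three theorems are deduced in Section \ref{sec:Chow}.

\subsection{Notation and conventions}

We use the notation of \cite{Ba}. In particular $S_F$ is the set of $F$-orbits in $S$, and $F^\delta$ is the Frobenius of a split $\F_{q^\delta}$-structure. Cohomology has coefficients in $\Ql$, and Tate twists are omitted. A class is \emph{algebraic} if it lies in the $\Ql$-span of cycle classes. A subscript $\rho$ or $\psi$ denotes an isotypic component. Neither the varieties nor the unipotent representations depend on the centre or the isogeny type of $G$, so we choose these freely.

Fix an $F$-stable pair $T\subset B$. We call a root \emph{positive} if it belongs to the Borel subgroup \emph{opposite} to $B$. For $I\subset S$, let $w_I$ be the longest element of $W_I$, and let $P_I\supset B$ be the standard parabolic subgroup, with Levi subgroup $L_I$. Let $V_I$ be the unipotent radical of the opposite parabolic subgroup. We put $\cP_I=G/P_I$, with base point $o$ and big cell $V_Io$.

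A smooth projective $G^F$-variety is \emph{admissible} if it is the equivariant image of a finite disjoint union of varieties $\Xb(w)$. An example is $X(\underline{x_1},\dots,\underline{x_n})$ when each $x_i$ is of the form $w_I$.

\section{Algebraic unipotent representations}\label{sec:alg}

\subsection{Results from the literature}

Besides Lusztig's classification of unipotent representations \cite{Lu84}, we use the following.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R:prod} The cycle map $\CH^k(\Xb(w)\times\Xb(w'))^{G^F}_{\Ql}\to H^{2k}(\Xb(w)\times\Xb(w'))^{G^F}$ is bijective \cite[3.4.2, 3.4.3]{DMR}.

\item\label{R:parity} The constituents $\rho$ of $H^*(\Xb(w))$ are unipotent. The eigenvalues of $F^\delta$ on $H^*(\Xb(w))_\rho$ lie in a coset of $q^{\delta\mathbb Z}$ that depends only on $\rho$ \cite[3.9]{Lu78}. By purity, $\rho$ occurs only in even degrees or only in odd degrees, and we call it \emph{even} or \emph{odd} accordingly. A cuspidal $\rho$ has the parity of $|S_F|$. Indeed, it occurs in degree $l(x)$ for $x$ minimal with $\langle\rho,R_x\rangle\neq0$ \cite[3.3.21]{DMR}, and $xF$ is elliptic, so $l(x)\equiv|S_F|\bmod2$.

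\item\label{R:Hecke} Put $\ch(h)=\sum_E\tr(hF,\tilde E_v)R_{\tilde E}$ and $b_x=v^{l(x)}C'_x$, so that $b_s=1+T_s$. By \cite[Theorem 3.8]{Lu84} and \cite[3.3.8]{DMR},
\[
\sum_i(-v)^i\,[IH^i(X(\underline{x_1},\dots,\underline{x_n}))]=\ch(b_{x_1}\cdots b_{x_n}).
\]

\item\label{R:van} We have $H^i_c(X(w))=0$ for $i<l(w)$, and $H^i(X(w))^{G^F}=0$ for $i>0$ \cite[3.3.22, 3.3.14]{DMR}.

\item\label{R:Cox} Let $c$ be $F$-Coxeter and $r=|S_F|$. Then $H^*_c(X(c))$ is multiplicity free. Its constituents lie in the Harish-Chandra series $(L_J,\tau)$, where $\tau$ is a cuspidal constituent of the cohomology of a Coxeter variety of $L_J$. If $J$ has $m$ orbits, this series contributes one constituent to $H_c^{r+j}$, of weight $m+2j$, for each $0\le j\le r-m$. The possible $\tau$ and their Frobenius eigenvalues are listed in \cite[\S\S6--7]{Lu76}.
\end{enumerate}

\subsection{Reduction to the cuspidal case}

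\begin{definition}
A unipotent representation $\rho$ is \emph{algebraic} if $H^*(\Xb(w))_\rho$ contains a nonzero algebraic class for some $w\in F^+$.
\end{definition}

\begin{lemma}\label{lem:dichotomy}
If $Z$ is admissible, the space of algebraic classes in $H^*(Z)$ is the sum of the $H^*(Z)_\rho$ with $\rho$ algebraic.
\end{lemma}
\begin{proof}
Pullback along a surjection of smooth projective varieties is injective, and pushforward is surjective. So we may assume $Z=\Xb(w)$. Suppose that a copy of $\rho$ in $H^{2k}(\Xb(w'))$ consists of algebraic classes. Then $\rho$ is even, and $H^*(Z)_\rho$ is spanned by the images of this copy under equivariant maps $H^{2k}(\Xb(w'))\to H^{2j}(Z)$. By \ref{R:prod}, these maps are induced by correspondences.
\end{proof}

\begin{lemma}\label{lem:HC}
Let $\rho$ lie in the Harish-Chandra series $(L_J,\tau)$. Then $\rho$ and $\tau$ have the same parity, and $\rho$ is algebraic if $\tau$ is.
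\end{lemma}
\begin{proof}
For a word $w$ in $J$, the variety $\Xb(w)$ is a disjoint union of copies of $\Xb_{L_J}(w)$. Its cohomology and its space of algebraic classes are therefore obtained by Harish-Chandra induction.
\end{proof}

In particular the principal series is algebraic. Sections \ref{sec:Wh} and \ref{sec:cusp} prove the following.

\begin{theorem}\label{thm:alg}
Outside type ${}^2F_4$, every even unipotent representation is algebraic. In type ${}^2F_4$, every constituent of a group $H^2(\Xb(w))$ is algebraic.
\end{theorem}

A subset $J$ that carries a cuspidal unipotent representation is empty or connected. By Lemma \ref{lem:HC} we may thus assume that $\rho$ is cuspidal. Type $A_n$ has no such $\rho$, and those of types $E_7$, ${}^2B_2$ and ${}^2G_2$ are odd.

\section{Whittaker models on partial flag varieties}\label{sec:Wh}

\subsection{Nondegenerate characters}

Fix $I\subset S$. Put $I'=I\cap F(I)$ and $K=V_I\cap V_{F(I)}$, and assume $F^2(I)=I$. Let $\mu$ be the coweight with value $0$ on the simple roots in $I$ and $1$ on the others. We call $\langle\beta,\mu\rangle$ the \emph{level} of a root $\beta$. The quotient of $V_I$ by the root subgroups of level at least two is a representation of $L_I$. A linear form on it is a \emph{linear character} of $V_I$.

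Let $\Lambda$ be the space of those restrictions to $K$ of linear characters that are invariant under conjugation by $V_{I'}$. It has coordinates $\lambda_\beta$, given by $\lambda(x_\beta(t))=\lambda_\beta t$ for certain roots $\beta$ of level one. We give the monomial $\prod\lambda_{\beta_i}$ the weight $\sum\beta_i$.

\begin{definition}
An element $\lambda\in\Lambda$ is \emph{nondegenerate} if $\Delta(\lambda)\ne0$ for some $L_{I'}$-semi-invariant polynomial $\Delta$ whose weight is dominant with stabiliser $W_{I'}$. A point of a partial flag variety is \emph{irrelevant} if it is fixed by a subgroup $\mathbb G_a\subset K$ on which $\lambda$ is a nonzero linear function.
\end{definition}

The next proof is the usual Hilbert--Mumford argument.

\begin{lemma}\label{lem:bigcell}
If $\lambda$ is nondegenerate, every point of $\cP_I$ outside the big cell is irrelevant.
\end{lemma}
\begin{proof}
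Write the point as $ulxo$ with $u\in V_{I'}$, $l\in L_{I'}$ and $x\in W$, and suppose that it is not irrelevant. Put $\lambda'=\lambda\circ\mathrm{ad}(l)$. The root subgroup $U_\beta$ fixes $xo$ when $\langle\beta,x\mu\rangle\le0$. So $\lambda'_\beta\neq0$ implies $\langle\beta,x\mu\rangle\ge1=\langle\beta,\mu\rangle$.

Some monomial of $\Delta$ is nonzero at $\lambda'$. Hence the weight $\chi$ of $\Delta$ satisfies $\langle\chi,\mu-x\mu\rangle\le0$. Now $\mu-x\mu$ is a nonnegative combination of simple coroots, so it involves only coroots in $I'$. It is therefore orthogonal to $\mu$. As $|x\mu|=|\mu|$, we get $x\mu=\mu$, and the point lies in the big cell.
\end{proof}

Let $\cL_\lambda$ be the pullback along $\lambda$ of a fixed nontrivial Artin--Schreier sheaf for $\F_p$. Assume $F^*\cL_\lambda\cong\cL_\lambda$. Then $\cL_\lambda$ is the $\psi$-part of the direct image of $\Ql$ under the Lang map $u\mapsto u^{-1}F(u)$, for a character $\psi$ of $K^F$. For a complex $\cK$ on $\cP_J\times\cP_{F(J)}$, write $\cK(y,Fy)$ for its restriction to the graph of $F$, and put $\bT(\cK)=H^*(\cP_J,\cK(y,Fy))$.

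\begin{lemma}\label{lem:irrelevant}
Let $\cK$ be $K$-equivariant, and let $Y\subset\cP_J$ be a locally closed $K$-stable set of irrelevant points. Then $H^*_c(Y,\cK(y,Fy))_{\psi^{\pm1}}=0$.
\end{lemma}
\begin{proof}
Consider $\cK(uy,Fy)\otimes\cL_{\pm\lambda}(u)$ on $K\times Y$. For fixed $y$, the first factor is constant along the cosets of the stabiliser of $y$. So the direct image with compact supports to $Y$ vanishes. On the other hand, substituting $u=F(g)^{-1}g$ turns the first factor into $\cK(gy,F(gy))$. Hence the cohomology with compact supports of our complex is a shift of $H^*_c(Y,\cK(y,Fy))_{\psi^{\mp1}}$.
\end{proof}

\subsection{The Whittaker functor}

For the rest of this section, $F$ is a Frobenius and $F(I)=I$, so $K=V_I$. We assume that $\lambda$ is nondegenerate and $\lambda\circ F=\lambda^q$. Write $\cP=\cP_I$ and $L=L_I$. For a $G$-equivariant complex $\cK$ on $\cP\times\cP$, define
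\[
\Wh(\cK)=\Wh_\lambda(\cK)=H^*_c\bigl(V_I,\cK(o,uo)\otimes\cL_\lambda(u)\bigr).
\]
The stabiliser of $\lambda$ in $L$ acts on this space.

Let $\mathcal D$ be the set of longest representatives of $W_I\backslash W/W_I$. For $x\in\mathcal D$, let $\cI_x$ be the intersection complex of the corresponding orbit, shifted to be perverse on $\{o\}\times\cP$. Convolution is denoted by $*$.

\begin{lemma}\label{lem:Wh}
\begin{enumerate}
\item There are natural isomorphisms $\Wh(\cK*\cK')\cong\Wh(\cK)\otimes\Wh(\cK')$ and $\bT(\cK)_\psi\cong\Wh(\cK)$.
\item The space $\Wh(\cI_x)$ lies in degree $0$. Its dimension $d_x$ equals $d_{x^{-1}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $j$ be the inclusion of the big cell. By Lemma \ref{lem:bigcell}, a complex on $\cP$ that is $V_I$-equivariant against $\cL_\lambda$ has zero stalks outside the big cell. Hence $j_!\cL_\lambda=j_*\cL_\lambda$ and
\[
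\cK*j_!\cL_\lambda\cong j_!\cL_\lambda\otimes\Wh(\cK).
\]
Associativity of convolution gives the first isomorphism. For the second, Lemma \ref{lem:irrelevant} lets us restrict to the big cell. There $\cK(uo,F(u)o)=\cK(o,u^{-1}F(u)o)$, and we push forward along the Lang map.

Applying Verdier duality to the displayed formula gives $\Wh_\lambda(\cI_x)^*\cong\Wh_{-\lambda}(\cI_x)$. Both $\Wh_{\pm\lambda}(\cI_x)$ lie in degrees $\ge0$ by Artin vanishing, so they lie in degree $0$. Finally, inversion on $V_I$ gives $\Wh_\lambda(\cI_{x^{-1}})\cong\Wh_{-\lambda}(\cI_x)$.
\end{proof}

Let $\mathbf c$ be the two-sided cell of $w_I$. Let $\cF$ be the corresponding family of unipotent representations, in the convention where $w_0$ corresponds to the trivial representation. Let $\mathcal G$ be Lusztig's finite group for this family. Write $M(\mathcal G)$ for the set of conjugacy classes of pairs $(a,\sigma)$ with $a\in\mathcal G$ and $\sigma\in\mathrm{Irr}\,Z_{\mathcal G}(a)$. We make the following hypothesis.
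\begin{quote}
(H) We have $|\cF|=|M(\mathcal G)|$. There is a subgroup $\Gamma\subset L^F$, isomorphic to $\mathcal G$, that fixes $\lambda$ and acts faithfully on $\bigoplus_x\Wh(\cI_x)$.
\end{quote}
The first condition holds by \cite[Theorem 4.23]{Lu84} in all the cases we consider.

\begin{proposition}\label{prop:full}
Assume {\rm(H)}. Then $\Wh(\cI_x)=0$ for $x\notin\mathbf c$. The nonzero $\Wh(\cI_x)$ are the irreducible representations of $\Gamma$, each occurring once.
\end{proposition}
\begin{proof}
We use the $a$-function and the asymptotic ring $J$ \cite[Chapters 13--20]{Lu03}. Let $h_{x,y,z}$ be the structure constants of the basis $(C'_x)$, and put $\pi_I=v^{-l(w_I)}\sum_{x\in W_I}v^{2l(x)}$. The graded multiplicity of $\cI_z$ in $\cI_x*\cI_y$ is $h_{x,y,z}/\pi_I$. By Lemma \ref{lem:Wh}, it is constant in $v$ whenever $d_z\ne0$.

Suppose $d_z\neq0$. Take $x=z$, and let $y$ be the distinguished involution in the left cell of $z$, which lies in $\mathcal D$. Then $h_{z,y,z}$ has degree $a(z)$, so $a(z)=l(w_I)=a(w_I)$. As $z\le_Lw_I$ and $z\le_Rw_I$, the element $z$ lies in both the left cell and the right cell of $w_I$.

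It follows that $t_x\mapsto d_x$ is a one-dimensional representation of $t_{w_I}Jt_{w_I}$. It has the form $t_{w_I}E$ for some $E$ attached to $\mathbf c$. The orthogonality relations in $J$ give
\[
\sum_xd_x^2=\sum_xd_xd_{x^{-1}}=f_E\le|\mathcal G|.
\]
The last inequality holds because $f_E=|Z_{\mathcal G}(a)|/\dim\sigma$ for some $(a,\sigma)\in M(\mathcal G)$ \cite[Chapter 4]{Lu84}.

Every irreducible representation of $\Gamma$ occurs in a tensor power of a faithful one, and hence in some $\Wh(\cI_x)$. So $\Ql[\Gamma]\to\prod_x\End\Wh(\cI_x)$ is injective. Comparing dimensions shows that it is bijective.
\end{proof}

\subsection{Varying the rational form}

We keep hypothesis (H). For $a\in\Gamma$, choose $l_a\in L$ with $l_a^{-1}F(l_a)=a$, and put $\lambda_a=\lambda\circ\mathrm{ad}(l_a^{-1})$. Then $\lambda_a\circ F=\lambda_a^q$, so $\lambda_a$ defines a character $\psi_a$ of $V_I^F$. Conjugation by $l_a$ embeds $Z_\Gamma(a)$ in the stabiliser of $\psi_a$ in $L^F$. Translation by $l_a$ identifies $\Wh_{\lambda_a}$ with $\Wh_\lambda$ and turns $F$ into $aF$.

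Let $\mathcal X$ be the disjoint union of the Bott--Samelson varieties $\mathcal O(\underline{s_1},\dots,\underline{s_n})$ over all words of length at most $N$. The first and last Borel subgroups give maps $\mathrm s,\mathrm t\colon\mathcal X\to\cP$. Put $\cK=(\mathrm s,\mathrm t)_*\Ql$. By the decomposition theorem, $\cK$ and $\cK*\cK$ are sums of shifts of the $\cI_x$. We take $N$ so large that $R=\Wh(\cK)$ contains the regular representation of $\Gamma$. The variety
\[
Z=\{(x,x')\in\mathcal X^2:\ \mathrm t(x)=\mathrm s(x'),\ \mathrm t(x')=F\mathrm s(x)\}
\]
is a disjoint union of varieties of the form $X(\underline{s_1},\dots,\underline{w_I},\underline{s'_1},\dots,\underline{w_I})$, so it is admissible. Since $H^*(Z)=\bT(\cK*\cK)$, Lemma \ref{lem:Wh} gives
\begin{equation}\label{eq:ident}
H^*(Z)_{\psi_a}\cong R\otimes R\qquad\text{for every }a\in\Gamma.
\end{equation}

We need a geometric form of this isomorphism. Let $\mathcal Y\subset\mathcal X$ be the smooth variety defined by $\mathrm s(y)=o$ and $\mathrm t(y)\in V_Io$. Write $\mathrm t(y)=\pi(y)o$ with $\pi(y)\in V_I$. The open set $Z^\circ$ where $\mathrm s(x)$ and $\mathrm s(x')$ lie in the big cell is
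\[
Z^\circ=\{(u,y,y')\in V_I\times\mathcal Y^2:\ u^{-1}F(u)=\pi(y)\pi(y')\},
\]
via $x=uy$ and $x'=u\pi(y)y'$. The cyclic shift $\sh(x,x')=(x',Fx)$ is a $G^F$-equivariant universal homeomorphism of $Z$.

The complement of $Z^\circ$ has no $\psi_a^{\pm1}$-isotypic cohomology. This follows from Lemma \ref{lem:irrelevant} on the locus where $\mathrm s(x)$ is outside the big cell, and from the same lemma after applying $\sh$ on the remaining locus. By duality, the maps $H^*_c(Z^\circ)\to H^*(Z)\to H^*(Z^\circ)$ are bijective on $\psi_a$-parts. Through $l_a$, the quotient $Z^\circ/\ker\psi_a$ is the covering
\begin{equation}\label{eq:AS}
z^p-z=\lambda(\pi(y))+\lambda(\pi(y'))
\end{equation}
of $\mathcal Y^2$. This gives \eqref{eq:ident} again, and it has two consequences.
\begin{enumerate}[label=(\roman*)]
\item Every cycle on $Z^\circ$ extends to $Z$. So the algebraic classes in $H^*(Z)_{\psi_a}$ correspond to a subspace $\mathrm{Alg}\subset R\otimes R$ that is determined by \eqref{eq:AS}. It depends neither on $a$ nor on $F$.
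\item The map $\sh$ covers $(y,y')\mapsto(y',Fy)$. So it acts on $R\otimes R$ as the flip composed with $(aF)^*$ on one factor. Here $F^*$ is invertible and commutes with $\Gamma$.
\end{enumerate}

\begin{proposition}\label{prop:bijection}
There is a bijection $(a,\sigma)\mapsto\rho_{a,\sigma}$ from $M(\Gamma)$ to $\cF$ such that, for each $a$, the $\sigma$-isotypic part of $H^*(Z)_{\psi_a}$ is $(H^*(Z)_{\rho_{a,\sigma}})_{\psi_a}$.
\end{proposition}
\begin{proof}
Let $a$ run through representatives of the conjugacy classes of $\Gamma$. Let $\mathcal A$ be the image of the ungraded algebra $\End_{G^F}H^*(Z)$ in
\[
\mathcal E=\prod_a\End_{Z_\Gamma(a)}(R\otimes R).
\]
We first show that $\mathcal A=\mathcal E$. By Proposition \ref{prop:full}, every element of $\End_\Gamma(R\otimes R)$ is induced by morphisms from $\cK*\cK$ to its shifts. So $\mathcal A$ contains this algebra, embedded diagonally. By (ii), it then also contains $\vartheta=(a\otimes1)_a$.

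For $\gamma\in\Gamma$, let $R_\gamma\subset\Ql[\Gamma]\otimes\Ql[\Gamma]\subset R\otimes R$ be the span of the vectors $h\gamma\otimes h$. It is a copy of the regular representation. Restrict $\vartheta$ to $R_1$ and project to $R_\gamma\cong R_1$. In the factor indexed by $a$, the resulting operator is the projection onto the span of $\{h:h^{-1}ah=\gamma\}$. This set is a coset of $Z_\Gamma(a)$ if $a$ is conjugate to $\gamma$, and is empty otherwise. These projections and the right translations generate $\prod_a\End_{Z_\Gamma(a)}R_1$. The $\Gamma$-module $R\otimes R$ is a summand of a sum of copies of $R_1$, so $\mathcal A=\mathcal E$.

The simple factors of $\mathcal E$ are indexed by $M(\Gamma)$. Those of $\mathcal A$ are indexed by the set $\mathcal R$ of constituents $\rho$ of $H^*(Z)$ with $\rho_{\psi_a}\ne0$ for some $a$. Since $|M(\Gamma)|=|\cF|$, it remains to show that $\mathcal R\subset\cF$.

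Let $\rho\in\mathcal R$. It occurs in some $\bT(\cI_x)$. By Lemma \ref{lem:Wh} and Proposition \ref{prop:full}, it occurs in none with $x\notin\mathbf c$. Put $e=C'_{w_I}/\pi_I$. By \ref{R:Hecke}, the function $h\mapsto\langle\rho,\ch(h)\rangle$ is nonzero on the semisimple algebra $e\mathcal He$. It vanishes on the ideal spanned by the $C'_x$ with $x\in\mathcal D\setminus\mathbf c$. Hence there is an $E$ with $\langle\rho,R_{\tilde E}\rangle\ne0$ such that $eE_v$ is nonzero and is killed by this ideal. Such an $E$ is attached to $\mathbf c$, so $\rho\in\cF$.
\end{proof}

\begin{theorem}\label{thm:transport}
Assume {\rm(H)}. There is a nonzero idempotent $z\in\Ql[Z(\Gamma)]$, independent of $F$, such that $\rho_{a,\sigma}$ is algebraic if and only if $\sigma(z)\neq0$. In particular:
\begin{enumerate}
\item if $\Gamma$ has trivial centre, every member of $\cF$ is algebraic;
\item if $\Gamma$ is abelian, the number of non-algebraic members of $\cF$ is divisible by $|\Gamma|$.
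\end{enumerate}
\end{theorem}
\begin{proof}
Let $z_a\in\Ql[Z_\Gamma(a)]$ be the sum of the central idempotents of those $\sigma$ for which $\rho_{a,\sigma}$ is algebraic. By Lemma \ref{lem:dichotomy} and Proposition \ref{prop:bijection}, $\mathrm{Alg}=z_a(R\otimes R)$ for every $a$.

The idempotents $z_1$ and $z_a$ commute and have the same image on a faithful $\Ql[\Gamma]$-module, so they are equal. Thus $z=z_1$ is central in $\Ql[\Gamma]$ and is supported on each $Z_\Gamma(a)$. It is therefore supported on $Z(\Gamma)$. It is determined by $\mathrm{Alg}$, so it does not depend on $F$. It is nonzero because $\cF$ meets the principal series.
\end{proof}

\section{Cuspidal representations}\label{sec:cusp}

\subsection{Exceptional groups}

Let $G$ be adjoint of type $G_2$, $D_4$, $F_4$, $E_6$ or $E_8$, with $F$ a Frobenius that may be twisted. Let $I$ be the complement of one long simple root $\alpha$, of the type shown in the table below. Then $l(w_I)=1,3,4,7,16$ respectively. In each type there is only one family with this $a$-invariant. It contains all cuspidal unipotent representations, and its group is the one in the last column \cite[Chapters 4 and 8]{Lu84}.

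The level one quotient of $V_I$ is the Weyl module generated by the root vector $e_\alpha$. The orbit of the line through $e_\alpha$ is a product $\Pro^{m-1}\times Y$. So linear characters are the sections of a line bundle $\mathcal O(1)\boxtimes\mathcal M$ on this product, that is, $m$-tuples of sections of $\mathcal M$. We choose $\lambda$ so that these $m$ sections cut out the following smooth subvariety $\Sigma\subset Y$ of codimension $m$.
\[
\begin{array}{c|c|c|c|c|c|c}
G&I&m&Y&\mathcal M&\Sigma&\Gamma\\\hline
G_2&A_1&1&\Pro^1&\mathcal O(3)&\{0,1,\infty\}&S_3\\
D_4&A_1^3&2&\Pro^1\times\Pro^1&\mathcal O(1,1)&x_0y_0=x_1y_1=0&S_2\\
F_4&A_1A_2&2&\Pro^2&\mathcal O(2)&\text{four general points}&S_4\\
E_6&A_1A_2^2&2&\Pro^2\times\Pro^2&\mathcal O(1,1)&x_0y_0=x_1y_1=x_2y_2&S_3\\
E_8&A_3A_4&4&\mathrm{Gr}(2,5)&\mathcal O(1)&\text{quintic del Pezzo surface}&S_5
\end{array}
\]
The spaces of sections are well-known prehomogeneous spaces, compare \cite{WY}.

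In the first four rows, $\Gamma$ permutes the points or the coordinates. In the last row we take the split quintic del Pezzo surface, whose automorphism group is $S_5$ in every characteristic. Its anticanonical model has a Pfaffian resolution \cite{BE}, which exhibits it as a transversal linear section of $\mathrm{Gr}(2,5)$. The resolution is canonical, so $S_5$ acts on the Grassmannian. In every row, $\Gamma$ acts faithfully on $H^*(\Sigma)$.

All these data are defined over $\F_p$. They are also stable under the permutations of factors induced by $F$ in types ${}^3D_4$ and ${}^2E_6$. The centre of $L$ is $\mathbb G_m$, and it acts on $\lambda$ through the identity character up to sign. So we can scale $\lambda$ to get $\lambda\circ F=\lambda^q$, and $\Gamma$ lifts uniquely to a subgroup of $L^F$ fixing $\lambda$.

\begin{lemma}\label{lem:exc}
The character $\lambda$ is nondegenerate, and {\rm(H)} holds.
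\end{lemma}
\begin{proof}
Let $\mathsf H\subset\Pro^{m-1}\times Y$ be the zero locus of $\lambda$. It is smooth. Its fibres over $Y$ are $\Pro^{m-1}$ above $\Sigma$ and $\Pro^{m-2}$ elsewhere. So $H^*(\mathsf H)$ contains a shift of $H^*(\Sigma)$, and $\Gamma$ acts faithfully on it.

Consider the locus in $\Pro(\Lambda)$ of sections whose zero scheme is singular. Suppose that it has codimension at least two. Then its complement is simply connected, so the cohomology of the smooth zero loci is a constant local system. The connected group $L$ acts trivially on its global sections, which contradicts faithfulness. So this locus contains an $L$-stable hypersurface, and that hypersurface misses $\lambda$. Its equation is a semi-invariant whose weight is a positive multiple of the fundamental weight of $\alpha$. Thus $\lambda$ is nondegenerate.

Let $\cK_\alpha$ be the direct image of $\Ql$ under $\mathcal O(\underline{s_\alpha})\to\cP\times\cP$. The preimage of $\{o\}\times V_Io$ is the line bundle $L\times^{B\cap L}U_\alpha$, and $\lambda$ is linear on its fibres. So $\Wh(\cK_\alpha)$ is a shift of the cohomology of the preimage of $\mathsf H$ in $L/(B\cap L)$. This contains $H^*(\mathsf H)$, so $\Gamma$ acts faithfully.
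\end{proof}

Theorem \ref{thm:transport}(1) now settles the types $G_2$, $F_4$, $E_6$, ${}^2E_6$ and $E_8$. In split type $D_4$, the family consists of three principal series representations and one cuspidal representation. So $z=1$ by Theorem \ref{thm:transport}(2). As $z$ does not depend on $F$, this also settles type ${}^3D_4$.

\subsection{Symplectic and orthogonal groups}

A cuspidal unipotent representation exists only if $n=k(k+1)$ in types $B_n$ and $C_n$, and only if $n=k^2$ in types $D_n$ and ${}^2D_n$. It is then unique. For $p=2$, the special isogeny identifies the varieties of types $B_n$ and $C_n$ up to universal homeomorphism. So we assume $p\neq2$ in type $B$.

Decompose the natural module as $M_1\oplus\dots\oplus M_r\oplus M_0\oplus M_r^*\oplus\dots\oplus M_1^*$, with the following dimensions.
\[
\begin{array}{c|c|c|c}
&r&\dim M_j\ (1\le j\le r)&\dim M_0\\\hline
C&k&2j&0\\
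D,\ {}^2D&k-1&2j&2k\\
B&k&2j-1&2k+1
\end{array}
\]
Let $P_I$ be the stabiliser of the flag $N_j=M_1\oplus\dots\oplus M_j$. Truncated induction of the sign character of $W_I$ gives the special character whose symbol has entries $0,1,\dots,2k$, or $0,1,\dots,2k-1$ in type $D$. Its family is stable under tensoring with the sign character. So $\cF$ is the family of the cuspidal representation, and $\mathcal G=(\mathbb Z/2)^r$ \cite[4.5, 4.6, 8.1]{Lu84}.

The level one components of $u\in V_I$ are maps $u_j\colon M_j\to M_{j+1}$ for $j<r$, and a last map $u_r$. In type $C$, $u_r\colon M_r\to M_r^*$ is symmetric. In the other types, $u_r$ maps $M_r$ to $M_0$. So a linear character consists of maps $M_j^*\to M_{j+1}^*$, together with a quadratic form $Q$ on $M_r^*$ in type $C$, or a map from $M_r^*$ to the quadratic space $(M_0,Q)$ otherwise.

We choose $\lambda$ over $\F_q$ so that these maps are inclusions of nondegenerate quadratic spaces. If $\Delta_j$ is the discriminant of $Q$ on $M_j^*$, then $\prod_j\Delta_j^{r+1-j}$ shows that $\lambda$ is nondegenerate.

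The successive orthogonal complements in this chain are $k$ planes, preceded in type $B$ by the line $M_1^*$. Choose a rational reflection in each plane. Let $\Gamma$ consist of all products of these reflections in type $C$, and of the even products in type $D$. In type $B$, take all products, corrected by a sign on the line. Then $\Gamma\cong(\mathbb Z/2)^r$ lies in $L^F$ and fixes $\lambda$. Passing from $\lambda$ to $\lambda_a$ changes the Witt type of exactly those planes on which $a$ is a reflection.

\begin{lemma}\label{lem:classical}
Hypothesis {\rm(H)} holds.
\end{lemma}
\begin{proof}
Let $\phi$ be the additive character of $\F_q$ with $\psi=\phi\circ\lambda$. Suppose that $a$ acts trivially on every $\Wh(\cI_x)$. By the trace formula, $\sum_{u\in V_I^F}f(uo)\phi(\lambda(u))$ is unchanged when $\lambda$ is replaced by $\lambda_a$, for every $P_I^F$-invariant function $f$ on $\cP^F$. We show that such sums determine the Witt types.

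Fix $j$. Consider the isometries $g\colon x\mapsto x+t^{-1}\langle b,x\rangle b$, where $b$ is a rational vector in $N_{j-1}^\perp\setminus N_j^\perp$ and $t\in\F_q^\times$. In the orthogonal cases we require $t=-Q(b)$. Let $f(y)$ be the number of pairs $(b,t)$ with $go=y$. This function is $P_I^F$-invariant.

Write $b=\sum_me_m+b_0+\sum_{m\ge j}\xi_m$ with $e_m\in M_m$, $b_0\in M_0$ and $\xi_m\in M_m^*$, so that $\xi_j\ne0$. Put $t_m=t+\sum_{i\le m}\xi_i(e_i)$. In the orthogonal cases $t_r=-Q(b_0)$. Block Gaussian elimination shows that $go$ lies in the big cell if and only if all $t_m$ are nonzero. In that case $go=uo$ with
\[
\lambda(u)=\sum_{m=j}^{r-1}\frac{\xi_m(e_{m+1})}{t_m}+\frac{\eta}{t_r},
\]
where $\eta=Q(\xi_r)$ in type $C$ and $\eta=\langle\xi_r,b_0\rangle$ otherwise.

Regard $t_r$, respectively $b_0$, as the free variable, so that $t_{m-1}=t_m-\xi_m(e_m)$. Summing over $e_1,\dots,e_j$ gives a positive constant. Next sum over $e_{j+1}$ with $t_{j+1}$ fixed. The result is zero unless $\xi_j=c\,\xi_{j+1}$ for some $c\ne0$. In that case the relevant term of $\lambda(u)$ is $c(t_{j+1}/t_j-1)$, and
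\[
\sum_{c\neq0}\ \sum_{t_j\ne0}\phi\bigl(c(t_{j+1}/t_j-1)\bigr)=(q-1)-(q-2)=1.
\]
We continue in the same way up to $e_r$. Our sum is then a fixed positive multiple of $\sum_{\xi\in M_j^*\setminus0}\kappa(\xi)$, where
\[
\kappa(\xi)=\sum_{t_r\ne0}\phi(Q(\xi)/t_r)\quad\text{in type }C,\qquad
\kappa(\xi)=\sum_{Q(b_0)\neq0}\phi(-\langle\xi,b_0\rangle/Q(b_0))\quad\text{otherwise.}
\]
The value $\kappa(0)$ does not depend on $\lambda$, so we may include it.

In type $C$ the total is $\pm(q-1)q^j$, with sign the Witt type of $M_j^*$. In the other types, substitute $b_0\mapsto b_0/Q(b_0)$. The total becomes $|M_j^*|$ times the number of nonsingular vectors in the orthogonal complement of $M_j^*$ in $M_0$. That complement has even dimension, so this number determines its Witt type. Letting $j$ vary, we conclude that $a=1$.
\end{proof}

By induction on the rank and Lemma \ref{lem:HC}, every non-cuspidal member of $\cF$ is algebraic. So at most one member is not. Since $|\Gamma|\ge2$, Theorem \ref{thm:transport}(2) shows that the cuspidal member is algebraic too.

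\subsection{Unitary groups}

In the two remaining cases $F(I)\neq I$, and we compute directly. Put $A=V_I\cap L_{F(I)}$. Let $Z_I$ be the variety of those $y\in\cP_I$ for which $(y,Fy)$ lies in the closed $G$-orbit. It is smooth and is the image of $X(\underline{w_{F(I)}})$, so it is admissible. Let $Z_I^\circ$ be its intersection with the big cell.

\begin{lemma}\label{lem:Heis}
Let $\lambda$ be nondegenerate with $F^*\cL_\lambda\cong\cL_\lambda$, and put $f(x)=\lambda([x,F(x)])$ for $x\in A$. Then $Z_I^\circ/\ker\psi$ is the covering $z^p-z=f(x)$ of $A$. Moreover,
\[
H^*_c(A,\cL_f)\cong H^*(Z_I)_\psi\cong H^*(Z_I^\circ)_\psi .
\]
\end{lemma}
\begin{proof}
We have $V_I=KA$ and $V_{I'}/K=A\times F(A)$. The point $uo$ lies in $Z_I$ if and only if $u^{-1}F(u)\in F(A)A$. For $u=gx$ with $g\in K$ and $x\in A$, this condition reads $g^{-1}F(g)=[x,F(x)]$. This proves the first claim. The second follows from Lemmas \ref{lem:bigcell} and \ref{lem:irrelevant} and Poincar\'e duality.
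\end{proof}

Let $G=\mathrm{GL}(M)$ with a unitary Frobenius. The unipotent representations are $\rho_\nu=\pm R_{\tilde E_\nu}$ for partitions $\nu$ of $\dim M$, and $\rho_\nu$ is cuspidal exactly when $\nu=\kappa=(k,k-1,\dots,1)$.

Choose an $F$-fixed nilpotent element $e$ of Jordan type $\kappa$ with an $F$-stable Dynkin grading $M=\bigoplus M_i$, where $e$ has degree $-2$. Let $P_I$ be the stabiliser of the flag $(M_{\le2j})_j$. Its blocks have sizes $1,\dots,k$ in some order. The group $P_{F(I)}$ is the stabiliser of $(M_{\le2j+1})_j$, and $K$ consists of the $u$ for which $u-1$ raises degrees by at least two. Put $\lambda(u)=\tr(e(u-1))$. The semi-invariant $\prod_{i>0}\det(e^i\colon M_i\to M_{-i})^i$ shows that $\lambda$ is nondegenerate.

Here $A$ is a vector space, of dimension $m$ say. The pairing $\lambda([\cdot,\cdot])$ between $A$ and $F(A)$ is perfect, since $\mathrm{ad}\,e\colon\mathfrak g_1\to\mathfrak g_{-1}$ is bijective. By Lang's theorem, $f=\sum_{i=1}^mx_i^{q+1}$ in suitable coordinates. So $H^*(Z_I)_\psi$ is nonzero and lies in degree $m$. It comes from $H^1(\mathcal C)^{\otimes m}$, where $\mathcal C$ is the supersingular curve $z^p-z=x^{q+1}$. If $m$ is even, it is spanned by algebraic classes, by Tate's theorem \cite{Ta66} applied to $\mathcal C\times\mathcal C$.

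It remains to show that a constituent $\rho_\nu$ of $H^*(Z_I)$ with $(\rho_\nu)_\psi\neq0$ has $\nu=\kappa$. Indeed, $\rho_\kappa$ is then odd if $m$ is odd, and algebraic if $m$ is even.

Since $\rho_\nu$ occurs in $H^*(X(\underline{w_{F(I)}}))$, \ref{R:Hecke} shows that $E_\nu$ has a nonzero $W_{F(I)}$-fixed vector. So $\nu\trianglerighteq\kappa$.

Conversely, let $J$ have type $\nu$. Then $E_\nu$ has a nonzero $W_{F(J)}$-fixed vector. By \ref{R:Hecke}, $\rho_\nu$ occurs in the cohomology of some $X(\underline{s_1},\dots,\underline{s_n},\underline{w_{F(J)}})$. This cohomology is $\bT(\cK)$ for a $G$-equivariant complex $\cK$ on $\cP_J\times\cP_{F(J)}$. By Lemma \ref{lem:irrelevant}, some point $ulxo$ of $\cP_J$, written as in Lemma \ref{lem:bigcell}, is not irrelevant. Then $l^{-1}el$ is orthogonal to the degree two part of $\mathrm{Lie}(xP_Jx^{-1})$. For degree reasons it is orthogonal to the whole Lie algebra, so it lies in the nilradical. Thus $\kappa\trianglelefteq\nu'$, which gives $\nu\trianglelefteq\kappa'=\kappa$.

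\subsection{The Ree groups of type ${}^2F_4$}

Here $p=2$, and we write $q_0=q^2=2\theta^2$ with $\theta$ a power of $2$. Let $\rho$ be a cuspidal constituent of $H^2(\Xb(w))$. It occurs in $H^2_c(X(w'))$ for a subword $w'$ of full $F$-support. By \ref{R:van}, $w'$ is $F$-Coxeter. By \cite[\S7]{Lu76} there are five such $\rho$. They are distinguished by the eigenvalue $q_0\omega$ of $F^2$, where $\omega\in\{-1,\pm i,-\zeta_3^{\pm1}\}$. All other constituents of $H^2(\Xb(w))$ are in the principal series and have $\omega=1$. So it suffices to find an algebraic class for each of the five values of $\omega$.

Let $\alpha_1,\alpha_2$ be the long simple roots, and let $I=S\setminus\{s_2\}$. Then $A=U_{\alpha_2}U_{\alpha_1+\alpha_2}$, with coordinates $x_0,x_1$. The element $F(x)\in U_{\alpha_3}U_{\alpha_3+\alpha_4}$ has coordinates $x_0^\theta,x_1^\theta$. For $i,j\in\{0,1\}$, let $z_{ij}$ and $z'_{ij}$ be the coordinates on $K$ for the roots
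\[
\beta_{ij}=i\alpha_1+\alpha_2+\alpha_3+j\alpha_4,\qquad \beta'_{ij}=i\alpha_1+\alpha_2+2\alpha_3+2j\alpha_4.
\]
They satisfy $z_{ij}\circ F=(z'_{ji})^\theta$ and $z'_{ij}\circ F=z_{ji}^{2\theta}$. For $c\in\mathrm{GL}_2(\F_{q_0})$ put
\[
\lambda=\sum_{i,j}\bigl(c_{ij}z_{ij}+c_{ji}^{2\theta}z'_{ij}\bigr).
\]
The commutator relations in characteristic $2$ show that $\lambda\in\Lambda$, and the formulas for $F$ show that $F^*\cL_\lambda\cong\cL_\lambda$. The semi-invariant $\det(\lambda_{\beta_{ij}})^3\det(\lambda_{\beta'_{ij}})^2$ has weight $\varpi_2+\varpi_3$, so $\lambda$ is nondegenerate. Lemma \ref{lem:Heis} applies with
\[
f(x)=\sum_{i,j}\bigl(c_{ij}x_ix_j^\theta+c_{ji}^{2\theta}x_ix_j^{2\theta}\bigr).
\]
The leading form of $f$ has odd degree $2\theta+1$ and distinct roots. By \cite[8.4, 8.5]{De}, $H^*(Z_I)_\psi$ lies in degree $2$ and has dimension $(2\theta)^2=2q_0$.

\begin{lemma}
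The space $H^2(Z_I)_\psi$ consists of algebraic classes.
\end{lemma}
\begin{proof}
Choose $y\in A$ at which the leading form does not vanish. Modulo functions of the form $h^2+h$, the polynomial $f(ty+x)-f(ty)-f(x)$ equals $t^{2\theta}\varphi(x)$, where $\varphi$ is additive. On the line $A_1$ through $y$, the polynomial $\varphi$ has degree $4\theta^2$, so it is nonzero there. Let $A_2$ be the reduced identity component of $\ker\varphi$.

Then $A_1\times A_2\to A$ is an isogeny, and $\cL_f$ pulls back to an external tensor product. So $Z_I/\ker\psi$ is dominated by a product of curves. Its desingularisation therefore satisfies the Tate conjecture, with semisimple Frobenius \cite[\S5]{Ta94}. All eigenvalues on $H^2(Z_I)_\psi$ are $q_0$ times roots of unity, and the claim follows.
\end{proof}

The trace of $F^{2n}$ on this space is $S_n=\sum(-1)^{\Tr f(x)}$, where $x$ runs over $\F_{q_0^n}^2$ and $\Tr$ is the absolute trace. We have
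\[
\Tr f(x)=\Tr\sum_{i,j}c_{ij}(x_i+x_i^{q_0})x_j^\theta.
\]
Hence $S_1=q_0^2$, and $S_2=q_0^2\sum_{t\in\F_{q_0}^2}(-1)^{\Tr g(t)}$ with $g(t)=\sum c_{ij}t_it_j^\theta$. The degree $\theta+1$ of $g$ is prime to $q_0-1$. So $S_2=(r-1)q_0^3$, where $r$ is the number of zeros of $g$ in $\Pro^1(\F_{q_0})$.

Let $n_1$ and $n_2$ be the multiplicities of $\omega=1$ and $\omega=-1$. All traces are integers, so $\pm i$ have a common multiplicity $n_4$, and $-\zeta_3^{\pm1}$ have a common multiplicity $n_6$. The dimension and the values of $S_1$ and $S_2$ give
\[
n_1+n_2+2n_4+2n_6=2q_0,\qquad n_1-n_2+n_6=q_0,\qquad 4n_4+3n_6=(3-r)q_0.
\]
We make three choices of $c$.
\begin{itemize}
\item For $g=t_0t_1^\theta+t_1t_0^\theta$ we have $r=3$. Then $n_4=n_6=0$ and $n_2=q_0/2>0$.
\item For $g=t_0^{\theta+1}+t_1^{\theta+1}$ we have $r=1$. Since $3\nmid2q_0$, we get $n_4>0$.
\item The map $t\mapsto t^{\theta+1}+t$ is not injective on $\F_{q_0}$, so it misses some $b$, and $b\neq0$. For $g=t_0^{\theta+1}+t_0t_1^\theta+bt_1^{\theta+1}$ we have $r=0$. If $n_6$ were zero, we would get $n_1+n_2=q_0/2<n_1-n_2$. So $n_6>0$.
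\end{itemize}
All five values of $\omega$ occur. This completes the proof of Theorem \ref{thm:alg}.

\section{Rational Chow groups}\label{sec:Chow}

For $w=s_1\cdots s_n$, the boundary of $\Xb(w)$ is a divisor with normal crossings. It is the union of the smooth divisors $D_i=\Xb(s_1\cdots\widehat{s_i}\cdots s_n)$. The group $G^F$ permutes the components of each $D_i$ transitively, and $D_i$ is irreducible exactly when its word has full $F$-support \cite[\S2.2]{Ba}.

\subsection{Cycle map}

\begin{proof}[Proof of Theorem \ref{thm:Tate}]
Put $X=\Xb(w)$. By Theorem \ref{thm:alg} and Lemma \ref{lem:dichotomy}, the cycle map onto $H^{2k}(X)$ is surjective. For injectivity we use Soul\'e's weight argument \cite{So}.

By \ref{R:prod}, the algebra of $G^F$-invariant correspondences of degree zero on $X$ is $\prod_i\End_{G^F}H^i(X)$. In particular, the K\"unneth projectors lift to correspondences $\pi_i$ whose sum is the diagonal. Let $\xi\in\CH^k(X)_{\Ql}$ be homologically trivial. For a suitable $N$, it is killed by $\Phi=(F^{\delta N})^*-q^{\delta Nk}$. If $i\ne2k$, then $\Phi$ is invertible on $H^i(X)$. So $\pi_i$ is a multiple of $\Phi$ in our algebra, and $\pi_i\xi=0$.

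By hard Lefschetz, $H^{2n-2k}(X)$ has the same constituents as $H^{2k}(X)$, so it too consists of algebraic classes. Hence $\pi_{2k}$ is homologically equivalent to a sum $\sum\xi'_j\times\xi_j$ of products of cycles. After averaging over $G^F$, this is a rational equivalence by \ref{R:prod}. So $\xi=\pi_{2k}\xi=\sum\deg(\xi\cdot\xi'_j)\,\xi_j=0$.

Finally, $\CH^k(X(w))$ is the cokernel of $\bigoplus_i\CH^{k-1}(D_i)\to\CH^k(X)$. The weight spectral sequence identifies $H^{2k}(X(w))_{\rm pure}$ with the cokernel of $\bigoplus_iH^{2k-2}(D_i)\to H^{2k}(X)$. So the second isomorphism follows from the first.
\end{proof}

\subsection{The Coxeter case}

\begin{proof}[Proof of Theorem \ref{thm:Cox}]
Apply Poincar\'e duality to \ref{R:Cox}. A series $(L_J,\tau)$ in which $J$ has $m$ orbits contributes to $H^i(X(c))$ for $m\le i\le r$, with weight $2i-m$. This contribution is pure only for $i=m$. By Theorem \ref{thm:Tate}, $\CH^k(X(c))_{\Ql}$ therefore has one constituent for each such series with $m=2k$.

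By \cite[\S7]{Lu76}, the connected diagrams with a positive even number of orbits whose Coxeter variety has cuspidal constituents are
\[
B_2,\ G_2,\ {}^3D_4,\ {}^2F_4,\ D_4,\ F_4,\ {}^2E_6,\ E_6,\ E_8.
\]
They have $1,3,1,5,1,4,2,2,6$ cuspidal constituents respectively. The table lists the occurrences of these diagrams as $F$-stable subdiagrams.
\end{proof}

\subsection{The general case}

Put $\mathcal U(w)=\mathcal O(X(w))^\times\otimes\Ql$. The constants are torsion, so there is an exact sequence
\begin{equation}\label{eq:loc}
0\to\mathcal U(w)\xrightarrow{(\mathrm{div}_i)}\bigoplus_iH^0(D_i)\to\Pic(\Xb(w))_{\Ql}\to\Pic(X(w))_{\Ql}\to0.
\end{equation}
The map $(\mathrm{div}_i)$ factors through the Kummer map, so $\mathcal U(w)$ embeds in $H^1(X(w))$. The next lemma shows that the vanishing hypothesis in the main theorem of \cite{Ba} holds for all non-Coxeter words of full $F$-support.

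\begin{lemma}\label{lem:units}
If $w$ has full $F$-support and is not $F$-Coxeter, then $\mathcal U(w)=0$.
\end{lemma}
\begin{proof}
By \ref{R:van}, $\mathcal U(w)$ has no trivial constituent. So $\mathrm{div}_i=0$ whenever $D_i$ is irreducible.

Choose a subword $c$ that is $F$-Coxeter. For positions $i$ outside $c$, the divisor $D_i$ is irreducible. So units on $X(w)$ have no zero or pole along these divisors, and they restrict to units on $X(c)$. For a position $i$ in $c$, every component of $D_i$ meets $\Xb(c)$, by transitivity. Hence $\mathcal U(w)\to\mathcal U(c)$ is injective.

Some position $i$ in $c$ carries an $F$-orbit that occurs at least twice in $w$. For this $i$ the divisor $D_i$ is irreducible. So $\mathcal U(w)$ lies in the kernel of $\mathrm{div}_i$ on $\mathcal U(c)$, and it suffices to show that this kernel is zero.

By \eqref{eq:loc}, $\mathcal U(c)$ lies in the principal series part of $H^1(X(c))$, which is irreducible by \ref{R:Cox}. So we only need $\mathrm{div}_i\neq0$ on $\mathcal U(c)$. By \cite[2.6]{Lu76},
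\[
X(c)\cong\{u\in V_\varnothing:\ u^{-1}F(u)=x_{\alpha_1}(t_1)\cdots x_{\alpha_r}(t_r),\ t_1\cdots t_r\ne0\}.
\]
The coordinate $t_i$ is a unit on $X(c)$ that vanishes along a component of the $i$-th boundary divisor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Pic}]
Let $n=l(w)$. By \eqref{eq:loc}, Lemma \ref{lem:units}, Theorem \ref{thm:Tate} and hard Lefschetz, the character of $\Pic(X(w))_{\Ql}$ is
\[
[H^{2n-2}(\Xb(w))]-\sum_i[H^{2n-2}(D_i)].
\]
Expand $T_w=\prod_i(b_{s_i}-1)$ as an alternating sum over subwords, and apply \ref{R:Hecke}. Subwords of length at most $n-2$ contribute only in degrees at most $2n-4$. So the coefficient of $v^{2n-2}$ in $\ch(T_w)$ is the displayed character.
\end{proof}

\begin{exmp}
In type $G_2$, let $w=s_1s_2s_1s_2$, a case left open in \cite{Ba}. The trace of $T_w$ is a multiple of $v^4$ on the two-dimensional modules, and it is $v^8$, $v^4$, $v^4$ or $1$ on the others. The coefficient of $v^6$ is always zero, so $\Pic(X(w))_{\mathbb Q}=0$.

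In type $B_2$, let $w=s_1s_2s_1$. Then $a_E(w)=1$ for the reflection representation, $a_E(w)=-1$ for the character $(T_{s_1},T_{s_2})\mapsto(v^2,-1)$, and $a_E(w)=0$ otherwise. The resulting character is the sum of the principal series representation found in \cite[\S5.2]{Ba} and the cuspidal representation $\theta_{10}$. The latter is absent there because that computation uses the vanishing discussed after Theorem \ref{thm:Cox}.
\end{exmp}

\end{document}
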